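\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\UHP}{\mathbb H}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}

\title{The local topology of Cremer points of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
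We determine the local topology of Cremer points of rational maps. Every sufficiently small hedgehog is a Lelek fan (an abstract Cantor bouquet) of zero area, and its hairs are permuted by the irrational rotation. There is no restriction on the degree, the critical orbits, or the rotation number. The proof rests on uniform bounds for a local sector renormalization, which we derive from Fatou's bound on the number of attracting cycles.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Prologue}

Near an irrationally indifferent fixed point, a holomorphic map may or may not be a rotation in some coordinate. If it is, the local dynamics is completely understood. Cremer discovered in the 1920s that it need not be. The basic question is then what takes the place of the invariant disks.

P\'erez-Marco \cite{PM97} showed that an invariant continuum, the \emph{hedgehog}, always survives. For general germs it can be wild. Biswas \cite{Bis16} constructed hedgehogs of positive area, and hedgehogs whose fixed point is inaccessible from the complement. For rational maps, in contrast, one expects a single universal shape: a Cantor bouquet of arcs.

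So far this expectation has been approached through \emph{a priori} bounds for a renormalization that follows a critical orbit. Examples are the near-parabolic bounds of Inou and Shishikura \cite{IS08} and the pseudo-Siegel bounds of Dudko and Lyubich \cite{DL22}. The latter also underlie the rigidity theory of Dudko, Lim and Lyubich \cite{DLL26} for the quadratic family.

In this paper we prove the local form of the expected picture for \textbf{all rational maps and all rotation numbers}. We do not follow any critical orbit. The only global input is Fatou's theorem that a rational map of degree $d$ has at most $2d-2$ attracting cycles.

\section{Introduction}

We recall the relevant objects in \S\ref{ss:defs} and state the main theorems in \S\ref{ss:main}. The renormalization bounds behind them are described in \S\ref{ss:bounds}. Applications and earlier work are discussed in \S\ref{ss:appl} and \S\ref{ss:history}.

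\subsection{Hedgehogs and fans}\label{ss:defs}

Let $f(\zeta)=e^{2\pi i\theta}\zeta+O(\zeta^2)$, with $\theta$ irrational, be holomorphic and univalent on the disk $\D(0,\rho)$. The origin is a \emph{Cremer point} if $f$ is not linearizable there. In this case we call any continuum $H\subset\D(0,\rho)$ with
\[
0\in H,\qquad H\neq\{0\},\qquad f(H)=H
\]
a \emph{hedgehog}. By \cite{PM97}, every sufficiently small closed disk about $0$ contains a hedgehog that reaches its boundary.

A \emph{fan} is an arcwise connected continuum with exactly one branch point, its \emph{top}, in which any two subcontinua have connected intersection. It is a union of arcs, its \emph{hairs}, which meet only at the top. A fan with top $0$ is \emph{smooth} if $z^j\to z$ implies that the arcs $[0,z^j]$ converge to $[0,z]$ in the Hausdorff metric.

All smooth fans with a dense set of endpoints are homeomorphic \cite{Cha89,BO90}. This space is the \emph{Lelek fan}. It is the topological type of a Cantor bouquet together with its vertex \cite{AO93}.

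\subsection{The main theorems}\label{ss:main}

\begin{thmx}[Topology of Cremer points]\label{thm:A}
For every $d\ge2$ there is $c>0$ with the following property. Let $f$ be a rational map of degree $d$ with a Cremer fixed point at $0$ of rotation number $\theta$. Suppose that $f$ is holomorphic and univalent on $\D(0,\rho)$. Then for every hedgehog $H\subset\D(0,c\rho)$:
\begin{enumerate}
\item $H$ is a Lelek fan with top $0$.
\item There is a continuous map $\Theta:H\setminus\{0\}\to\R/\Z$ with $\Theta\circ f=\Theta+\theta$. Its non-empty fibers, with $0$ added, are the hairs of $H$. Its image has dense complement.
\item The point $0$ is accessible from $\C\setminus H$. Every other accessible point of $H$ is the endpoint of a hair.
\item $H$ has zero area.
\end{enumerate}
\end{thmx}

Periodic Cremer points are covered by passing to an iterate. The proof uses only one property of rational maps.

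\begin{thmx}[Germs with few attracting cycles]\label{thm:B}
For every $N\ge1$ there is $c>0$ with the following property. Let $f$ be holomorphic and univalent on $\D(0,\rho)$, with a Cremer point at $0$. Suppose that for every $t\in\C$ with $|t|<1$, the map $e^{2\pi it}f$ has at most $N$ attracting cycles contained in $\D(0,\rho)$. Then every hedgehog $H\subset\D(0,c\rho)$ satisfies \textnormal{(1)--(4)} of Theorem~\ref{thm:A}.
\end{thmx}

Theorem~\ref{thm:A} follows with $N=2d-2$, by Fatou's theorem \cite[\S8]{Mil06}.

\begin{remark}[What is not proved]
The constant $c$ does not depend on $\theta$, but it is small. We do not describe hedgehogs that come close to a critical point, in particular the Mother Hedgehogs of \cite{DL22,DLZ26}. Also, (1) concerns the homeomorphism type of $H$; we do not construct an ambient straightening.
\end{remark}

\subsection{Uniform bounds}\label{ss:bounds}

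We renormalize the whole family $e^{2\pi it}f$, in logarithmic coordinates. The families under consideration are called \emph{admissible}; see Definition~\ref{def:adm}.

\begin{thmx}[Uniform bounds]\label{thm:C}
For each $N$, the class of admissible families is invariant under a sector renormalization that retains all small hedgehogs. The changes of variables are uniformly contracting. Up to a bounded error, they send vertical lines to vertical lines without folding them. All the constants depend only on $N$.
\end{thmx}

The precise statement consists of Theorem~\ref{thm:bounds} and Proposition~\ref{prop:transfer}.

\subsection{Applications}\label{ss:appl}

\subsubsection{Arcs in Julia sets}
Milnor's problems in \cite{BL92} ask for arcs in Cremer Julia sets and for a topological model of these sets. Theorem~\ref{thm:A} gives a local statement in every degree.

\begin{corx}\label{cor:D}
Every Cremer point of a rational map is the top of arbitrarily small Lelek fans contained in the Julia set. In particular, it is the common endpoint of uncountably many otherwise disjoint arcs in the Julia set.
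\end{corx}

\subsubsection{Entire maps}
Every attracting cycle of an entire map attracts a singular value \cite{Ber93}. Hence Theorem~\ref{thm:B} applies to all entire maps with finitely many singular values.

\subsection{Historical remarks}\label{ss:history}

\subsubsection{Quadratic polynomials}
For rotation numbers of high type, Cheraghi \cite{Che25} proved that the postcritical set of a Cremer map in the Inou--Shishikura class is a Cantor bouquet; see also \cite{SY24}. For all quadratic polynomials with an irrationally indifferent fixed point, Dudko and Lyubich constructed a star-like Mother Hedgehog; see \cite{DL22} and \cite[\S4]{DLL26}. Lim \cite{Lim26} proved that its boundary has zero area, and announced its topological classification.

\subsubsection{Higher degree}
Cheraghi \cite{Che23} conjectured that every Cremer point of a rational map lies in a Cantor bouquet which is the closure of a critical orbit. Dudko, Luo and Zhang \cite{DLZ26} obtained pseudo-Siegel bounds for polynomials of any degree, and included the Cantor bouquet picture in their Conjecture~III. Theorem~\ref{thm:A} establishes the local counterpart of the Cremer case of these conjectures. To our knowledge, it was not known for any degree $d\ge3$.

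\subsubsection{Sources of the method}
Sector renormalization of germs is due to Douady, Ghys and Yoccoz \cite{Yoc95}. Risler \cite{Ris99} applied it to families with complex rotation numbers. Turning many nearly neutral cycles into attracting ones is Fatou's idea \cite{Fat20}, and we combine it with the Wiman--Valiron method in Macintyre's form \cite{Mac38}.

The comparison with a vector field is classical in parabolic implosion; see for instance \cite{BC12}. Our Fatou coordinates follow \cite{Shi00}, and the order on hairs is the head-start order of \cite{RRRS11}. Deducing topology from the shape of the changes of variables is the strategy of \cite{Che23,Che25}. Pulling back holes to obtain zero area is as in \cite{Lim26}.

\section{Outline, notations, and conventions}

\subsection{Summary of the main steps}

\subsubsection{Doubling}
Write the lifted map as $F(z)=z+\xi(z)$. If the maximum of $|\xi|$ over horizontal lines decayed too fast, then somewhere $\xi$ would look like a rapidly oscillating exponential. A small complex change of the rotation number would then create $N+1$ attracting fixed points. Hence this maximum satisfies a doubling estimate.

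\subsubsection{The flower}
The map $F$ is close to the time-one map of a vector field. The closed trajectories around the fixed point fill a \emph{flower}, whose petals can be arbitrarily long. Doubling implies that the petals neither fold nor spiral.

\subsubsection{Renormalization}
The flower contains the hedgehog. The first return maps to a sector of the flower form a new family with the same bound $N$, so the argument can be repeated.

\subsubsection{Hairs}
The resulting tower gives the angle function $\Theta$ and a linear order on each fiber. Non-linearizability forces a dense set of fibers to be empty, and this splits the hedgehog into arcs.

\subsection{Organization}
Sections \ref{sec:doubling}, \ref{sec:flower} and \ref{sec:renorm} carry out the first three steps. Section~\ref{sec:tower} constructs $\Theta$. Section~\ref{sec:topology} proves Theorem~\ref{thm:B} and Corollary~\ref{cor:D}.

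\subsection{Notation and conventions}
We denote the upper half-plane by $\UHP$ and call $\im z$ the \emph{height} of $z$. The $j$-th \emph{band} is $\{j\le\im z\le j+1\}$.

The integer $N$ is fixed. The constants implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $N$. The remaining constants are chosen in the order
\[
C,\quad A,\quad \eps,\quad h_1,\quad h_0,\quad h_*.
\]
Each one depends on $N$ and on the earlier ones. The number $\eps<1/10$ is small and the others are large. We put $\eta=e^{-2\pi h_0}$.

\section{Counting attracting cycles}\label{sec:doubling}

This is the only section in which the bound on the number of attracting cycles is used to prove an estimate.

\begin{definition}\label{def:adm}
An \emph{admissible family} with irrational rotation number $\alpha\in(0,\frac12)$ is a family $F_t(z)=z+\xi_t(z)$, holomorphic in $(t,z)\in\{|t|<\eps\}\times\UHP$, such that for all $t$:
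\begin{enumerate}[label=(A\arabic*)]
\item $\xi_t(z+1)=\xi_t(z)$ and $|\xi_t(z)-\alpha-t|\le e^{-2\pi\im z}$;
\item $F_t$ has at most $N$ attracting cycles in $\UHP/\Z$.
\end{enumerate}
We write $F=F_0$ and $\xi=\xi_0$.
\end{definition}

A family satisfying (A1) and (A2) with $\alpha\in(-\frac12,0)$ becomes admissible after the \emph{reflection} $z\mapsto-\bar z$, $t\mapsto-\bar t$. By the Schwarz lemma in $t$,
\begin{equation}\label{eq:t}
|\xi_t(z)-\xi(z)-t|\le 2\eps^{-1}e^{-2\pi\im z}\,|t|.
\end{equation}
Put
\[
U(y)=\max_{\im z=y}|\xi(z)|,\qquad V(y)=\min\{U(y),e^{-2\pi y}\}.
\]
The function $\log U$ is convex and non-increasing, and $U\ge\alpha$.

\begin{proposition}[Doubling]\label{prop:doubling}
If $h_1$ is large, then $U(y-1)\lesssim U(y)$ for all $y\ge h_1$.
\end{proposition}

\begin{proof}
Take $h_1$ with $e^{-2\pi(h_1-2)}\le\eps/8$. If $\alpha\ge\eps/4$, then $\alpha/2\le|\xi|\le3\alpha/2$ above height $h_1-2$, and we are done. So let $\alpha<\eps/4$. Then $U<\eps$ on $[h_1-2,\infty)$.

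Let $\nu(y)\ge0$ be minus the right derivative of $\log U$. It is non-increasing, so it suffices to bound $\nu(h_1-1)$. Let $R$ be large depending on $N$, and suppose that $\nu(h_1-1)\ge4R(1+R^2)$.

\smallskip\noindent\emph{Step 1: a window of almost constant slope.}
Put $y_0=h_1-1$ and $y_{j+1}=y_j-2R/\nu(y_j)$. Suppose that $\nu(y_{j+1})>(1+R^{-2})\nu(y_j)$ for all $j$. Then the total displacement is at most $\frac12$, so $\nu$ is unbounded on $[h_1-2,h_1-1]$, which is absurd.

Hence, for the first $j$ at which this inequality fails, the slope lies between $\nu:=\nu(y_j)$ and $(1+R^{-2})\nu$ on the interval $[y_{j+1},y_j]\subset[h_1-2,h_1-1]$. Let $y$ be the midpoint of this interval. Choose $z_0$ of height $y$ with $|\xi(z_0)|=U(y)$.

\smallskip\noindent\emph{Step 2: comparison with an exponential.}
The function
\[
u\mapsto e^{-iu}\,\xi(z_0+u/\nu)/\xi(z_0)
\]
equals $1$ at $0$, and its modulus is at most $e^{1/R}$ on $|u|<R$. By the Schwarz--Pick lemma, it is as close to $1$ as we wish on $|u|\le2\pi(N+2)$, provided that $R$ is large.

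\smallskip\noindent\emph{Step 3: attracting fixed points.}
Let $t=-iU(y)$, so that $|t|<\eps$. Write $-t=\xi(z_0)e^{iu_0}$ with $u_0\in[0,2\pi)$. By Step 2 and \eqref{eq:t}, if $R$ and then $h_1$ are large, the function $\xi_t(z_0+u/\nu)/(-t)$ is as close as we wish to $e^{i(u-u_0)}-1$ on $|u|\le2\pi(N+2)$.

It therefore has zeros near $u_0+2\pi k$ for $k=0,\dots,N$, with derivative close to $i$. These give $N+1$ fixed points of $F_t$. They are distinct modulo $\Z$ because $R/\nu<\frac14$.

At each of them, the argument of $\xi_t'$ is within $\pi/4$ of that of $-i\nu t=-\nu U(y)<0$. Also $|\xi_t'|<1$, by (A1) and Cauchy's estimate. Hence $|1+\xi_t'|<1$, which contradicts (A2).
\end{proof}

\begin{corollary}\label{cor:good}
Let $y\ge h_1$.
\begin{enumerate}
\item $|\xi'(z)|+|\xi''(z)|\lesssim V(y)$ for $\im z\ge y$.
\item There is $y'\in[y,y+1]$ such that $|\xi|\asymp U(y')$ on the whole line $\im z=y'$.
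\end{enumerate}
\end{corollary}

\begin{proof}
For (1), apply Cauchy's estimate to $\xi$ and to $\xi-\alpha$.

For (2), the periodic functions $\xi(z+iy)/U(y)$ are uniformly bounded on $\im z>-1$, and their maximum modulus on $\R$ is $1$. So they form a normal family with no zero limit. Each limit has no zeros on some horizontal line of height in $[0,1]$. The claim follows by compactness.
\end{proof}

We call the heights and lines in (2) \emph{good}. We also take $h_1$ so large that $F$ is injective on $\{\im z>h_1\}$.

\section{The flower}\label{sec:flower}

In this section we replace $F$ by a vector field and control the region filled by its closed trajectories. The main result is Proposition~\ref{prop:flower}.

\subsection{The vector field}
Let $h_0\ge h_1+5$ be a large integer. On $\{\im z>h_0-3\}$ put
\[
X=\frac{\xi}{1+\xi'/2}.
\]
At height $y$ we have
\[
X=\xi\cdot\big(1+O(V(y))\big),\qquad |X|\le\tfrac35,\qquad |X'|\lesssim V(y).
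\]
Also $X\to\alpha$ as $y\to\infty$.

In the coordinate $e^{2\pi iz}$, this vector field has a simple zero at the origin, so it is linearizable there. Thus the equation
\[
\sigma'=X\circ\sigma
\]
has a solution on some upper half-plane with $\sigma(w+1/\alpha)=\sigma(w)+1$ and with $\sigma(w)-\alpha w$ convergent at $i\infty$.

Extend $\sigma$ to the largest half-plane on which $\im\sigma>h_0$. By Liouville's theorem this is not the whole plane. After translating $w$, we may assume that it is $\UHP$ and that
\[
\sigma(w)-\alpha w\to im\quad\text{as }\im w\to\infty,\qquad m\in\R.
\]
Write $y(w)=\im\sigma(w)$. The differential equation extends $\sigma$ across $\R$. By maximality,
\begin{equation}\label{eq:touch}
y(x_0)=h_0\quad\text{for some }x_0\in\R.
\end{equation}
We call $\sigma(\UHP)$ the \emph{flower}.

Define $\hat\sigma$ on $\overline\D$ by $\hat\sigma(e^{2\pi i\alpha w})=e^{2\pi i\sigma(w)}$. On each circle about $0$ it parametrizes a periodic trajectory of winding number one. So it is injective on each such circle, and hence on $\overline\D$. Koebe's theorems for $\hat\sigma$ give
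\begin{align}
|X(\sigma(w))|&\le\alpha\coth(\pi\alpha\im w)\lesssim1/\im w &&\text{if }0<\im w\le1/\alpha,\label{eq:K1}\\
\sigma(w)&=\alpha w+im+O(1),\qquad|X(\sigma(w))|\asymp\alpha &&\text{if }\im w\ge1/(2\alpha),\label{eq:K2}\\
\sigma(\{\im w>b\})&\supset\{\im z\ge m+\alpha b+\tfrac14\}&&\text{if }b\ge0.\label{eq:K3}
\end{align}
By \eqref{eq:K2}, \eqref{eq:K3} and doubling,
\begin{equation}\label{eq:deep}
U(y(w))\asymp\alpha\asymp|X(\sigma(w))|\qquad\text{if }\im w\ge1/\alpha.
\end{equation}

\subsection{The geometry of the flower}

\begin{proposition}\label{prop:flower}
The following hold for $w\in\overline\UHP$.
\begin{enumerate}
\item \textnormal{(No folding)} $y(w+is)\ge y(w)-O(1)$ for all $s\ge0$.
\item $|X(\sigma(w))|\asymp U(y(w))$.
\item Let $j\ge h_0$ be an integer. The set $\{j\le y(w)\le j+1\}$ meets each vertical line, and each horizontal segment of length $1/\alpha$, in a set of length $\lesssim1/U(j)$.
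\item \textnormal{(No spiraling)} $\re\sigma(w)=\alpha\re w+O(1)$.
\item $y(w)\le\alpha\im w+m+O(1)$. There is $x_*\in[0,1/\alpha)$ with $y(x_*)\ge m$, and $y(w)\ge\alpha\im w+m-O(1)$ on the line $\re w=x_*$.
\item \textnormal{(Holes)} For $h_0\le y\le m$, there is a point of height $y$ within distance $\frac12$ of which lies a disk of radius $\asymp1$ disjoint from the flower.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By \eqref{eq:K2} we may assume $\im w+s\le1/\alpha$. Suppose that $y(w+is)=y(w)-k$ with $k\ge2$. Choose a good height $y'\in[y(w)-k,y(w)-k+1]$. Let $w'$ be the first point above $w$ with $y(w')=y'$.

On the segment $[w,w']$ we have $|\sigma'|\lesssim U(y')$. Since $y'$ is good, \eqref{eq:K1} gives
\[
k-1\lesssim U(y')\im w'\lesssim|X(\sigma(w'))|\im w'\lesssim1.
\]

(2) By \eqref{eq:deep} we may assume $\im w<1/\alpha$. Write $U=U(y(w))$. Fix $k=O(1)$ with $k\ge1$, and a good height $y'\in[y(w)+k,y(w)+k+1]$. Let $w'$ be the first point above $w$ at which $y(w')=y'$ or $\im w'=1/\alpha$.

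By (1), we have $y=y(w)+O(1)$ on $[w,w']$. In both cases $|X(\sigma(w'))|\asymp U$, either because $y'$ is good or by \eqref{eq:deep}. So \eqref{eq:K1} gives
\begin{equation}\label{eq:time}
\im w'\lesssim1/U.
\end{equation}
The derivative of $\log X(\sigma(w))$ is $X'(\sigma(w))$, which is $O(U)$ on $[w,w']$. Hence $|X(\sigma(w))|\asymp|X(\sigma(w'))|\asymp U$.

(3) Take a vertical line, and let $w$ be its lowest point in the set. By (1) there is $k=O(1)$ such that the line never returns to the set after $y$ reaches $y(w)+k$. Below $\im w=1/\alpha$, the time needed to reach this value is bounded by \eqref{eq:time}. Above it, the time is $\lesssim1/\alpha\asymp1/U(j)$, by \eqref{eq:K2} and \eqref{eq:deep}.

Now let $J$ be the intersection with a horizontal period. Over each point of $J$ erect a vertical segment of length $c_1/U(j)$, where $c_1\asymp1$ is small. On these segments we have $j-1\le y\le j+2$, and $|\sigma'|\asymp U(j)$ by (2). Their union is mapped injectively into $\C/\Z$, and its image has area at most $3$. Therefore $|J|\,U(j)\lesssim1$.

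(4) By \eqref{eq:K2} it suffices to bound the variation of $\re\sigma(x+is)$ for $0\le s\le1/\alpha$. Write $X_s=X(\sigma(x+is))$. By (1), (2) and \eqref{eq:K1}, we have $|X_{s'}|\lesssim\min\{|X_s|,1/s'\}$ for $s\le s'\le1/\alpha$. Hence
\[
\int_s^{1/\alpha}|X_{s'}|^2\,ds'\lesssim|X_s|.
\]
Along the vertical line,
\[
\frac{d}{ds}\re\sigma=|X_s|^2\im\frac1{X_s},\qquad
\frac{d}{ds}\im\frac1{X_s}=-\re\frac{X'}{X}.
\]
By Fubini's theorem, the variation is
\[
\lesssim1+\int_0^{1/\alpha}\Big|\re\frac{X'}{X}\Big|\,|X_s|\,ds.
\]
By (2) and (3), the curve $s\mapsto\sigma(x+is)$ has length $O(1)$ in each band. So it suffices to show that $\sum_j\omega_j\lesssim1$, where $\omega_j$ is the supremum of $|\re(X'/X)|$ over the part of the flower in the $j$-th band. By (2), $\omega_j\lesssim1$ for each $j$.

Choose a good line in every band with $j\ge h_0-1$. On these lines $|X'/X|\lesssim1$. By the argument principle, $X$ has $O(1)$ zeros modulo $\Z$ above the lowest of them. So all but $O(1)$ bands lie in one of $O(1)$ zero-free horizontal strips bounded by good lines; the last strip is a half-plane.

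On such a strip, $X'/X$ is holomorphic, periodic and $O(1)$. Its constant Fourier coefficient lies in $2\pi i\Z$. Hence $|\re(X'/X)|\lesssim e^{-2\pi r}$ at distance $r\ge1$ from the boundary of the strip. This proves (4).

(5) The upper bound is Koebe's growth theorem. The mean of $y$ over a period of $\R$ is $m$, so $y(x_*)\ge m$ for some $x_*$. Above $x_*$, use (1) for $\im w\le1/\alpha$ and \eqref{eq:K2} for $\im w\geq 1/\alpha$.

(6) By \eqref{eq:touch} and (5), there is $x\in\R$ with $y(x)=y$. By (2), $X$ is nearly constant on a disk $B$ about $\sigma(x)$ of radius $\asymp1$, which we take smaller than $\frac12$. The primitive $\tau$ of $1/X$ with $\tau(\sigma(x))=x$ is nearly affine on $B$. So $\tau(B)$ contains a disk $\Delta$ centered at $x$ whose lower half pulls back to a set containing a disk of radius $\asymp1$.

The flower is forward invariant under the flow of $iX$. This flow carries each point over the lower half of $\Delta$ to $\sigma(\R)$, which is disjoint from the flower. So no such point belongs to the flower.
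\end{proof}

Put $E(w)=U(y(w))\,V(y(w))$. By doubling, $E$ changes by a bounded factor when $w$ moves by at most $1$. Summing Proposition~\ref{prop:flower}(3) over $j$, we obtain
\begin{equation}\label{eq:E}
\int_0^{1/\alpha}E(x+ib)\,dx\lesssim\eta,\qquad
\int_0^\infty E(x+ib)\,db\lesssim\eta,
\end{equation}
for all $b\ge0$ in the first integral and all $x\in\R$ in the second.

\section{Renormalization of admissible families}\label{sec:renorm}

We now return from the vector field to the maps $F_t$. In the coordinate $\sigma$ they are almost translations, and the errors are summable over a full turn. Throughout this section $|t|\le2\eps\alpha^2$. The constant $A$ is regarded as fixed; its value is given in Theorem~\ref{thm:bounds}.

\subsection{The dynamics in the flower}

\begin{lemma}\label{lem:G}
On $\{\im w\ge3\}$ there are maps $G_t(w)=w+1+e_t(w)$, holomorphic in $(t,w)$, with $\sigma\circ G_t=F_t\circ\sigma$. The function $e_t$ has period $1/\alpha$, tends to $t/\alpha$ at $i\infty$, and satisfies
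\[
|e_t(w)|\lesssim E(w)+|t|/\alpha.
\]
If $\eps$ and $\eta$ are small, then
\begin{equation}\label{eq:orbit}
|G_t^j(w)-w-j|\le\tfrac1{20}\qquad\text{for }\im w\ge6,\ |j|\le(A+3)/\alpha.
\end{equation}
\end{lemma}

\begin{proof}
Let $z=\sigma(w)$, and let $U$ and $V$ be evaluated at $y(w)$. On the disk of radius $2|\xi(z)|$ about $z$ we have $\xi=\xi(z)(1+O(V))$. On this disk, put
\[
\tau(z')=w+\int_z^{z'}\frac{du}{X(u)}.
\]
Then $|\tau-w|<3$. By uniqueness for the differential equation, $\sigma\circ\tau=\id$.

For $0\le r\le1$, Corollary~\ref{cor:good} gives
\[
\frac{\xi(z)}{X(z+r\xi(z))}=1+\big(\tfrac12-r\big)\xi'(z)+O(UV).
\]
Integrating in $r$ gives $\tau(F(z))=w+1+O(UV)$.

By \eqref{eq:t}, we have $|F_t(z)-F(z)|\le2|t|$. By Proposition~\ref{prop:flower}(2), we have $|\xi(z)|\gtrsim\alpha$. So $F_t(z)$ lies in the disk, and $G_t(w)=\tau(F_t(z))$ satisfies the stated bound. The periodicity and the limit follow from those of $\sigma$.

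In particular, $e_t$ is small. By Cauchy's estimate so is $e_t'$ on $\{\im w\ge4\}$, and $G_t$ is univalent there. As long as \eqref{eq:orbit} holds along an orbit, \eqref{eq:E} bounds the sum of $|e_t|$ along it by a constant times $A(\eta+\eps)$. Hence \eqref{eq:orbit} follows by induction on $|j|$.
\end{proof}

\subsection{Fatou coordinates}
Let $S_t$ be the image of $[0,1)\times[5,\infty)$ under
\[
\phi_t(x+ib)=x+ib+x\,e_t(ib).
\]
This is the half-open strip between the imaginary axis and its image under $G_t$. An orbit passing it at height at least $6$ visits it exactly once. Put
\[
\mathcal R=\{\im w>7,\ |\re w|<(A+2)/\alpha\}.
\]

\begin{lemma}\label{lem:L}
If $\eps$ and $\eta$ are small, there are univalent maps $L_t$ on $\mathcal R$, holomorphic in $(t,w)$, with $L_t\circ G_t=L_t+1$ and the following properties.
\begin{enumerate}
\item $|L_t(w)-w|\le\frac1{10}$ for $\im w\le12$.
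\item $L_t$ identifies the part of $S_t$ above height $8$, with its sides glued by $G_t$, with a subset of $\C/\Z$ containing $\{\im u\ge 8.5\}$.
\item $L_t'(w)\to\alpha/(\alpha+t)$ as $\im w\to\infty$.
\item $|L_0(w)-w|\le\frac1{10}$ on all of $\mathcal R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Beltrami coefficient of $\phi_t$ is $O(\eta+\eps)$ and is holomorphic in $t$. Extend it by zero below height $5$, and then periodically. Let $\psi_t$ be the solution of the Beltrami equation that fixes $0$ and $1$. It commutes with $w\mapsto w+1$, and it is holomorphic in $t$ \cite{AB60}.

Put $L_t=\psi_t\circ\phi_t^{-1}$ on $S_t$. This map is conformal. Differentiating $L_t\circ\phi_t=\psi_t$ with respect to $\bar t$ shows that it is holomorphic in $t$. Extend it by the equation $L_t\circ G_t=L_t+1$.

The extension is univalent, since $L_t$ is injective modulo $\Z$ on $S_t$. By \eqref{eq:orbit} it is defined on $\mathcal R$. Since $e_t$ is small, it is also defined on the disk of radius $b/2$ about $ib$, for every $b\ge20$.

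As the dilatation tends to zero, $\psi_t$ tends to the identity locally uniformly. Together with \eqref{eq:orbit}, this gives (1) and (2). Koebe's distortion theorem gives $L_t'(w)(G_t(w)-w)\to1$ as $\im w\to\infty$, which is (3).

For (4), write $L=L_0$. Near $w=ib$, Koebe's theorem gives $L''/L'=O(b^{-1})$ and $L'''/L'=O(b^{-2})$. Expand the identity $L(G_0(w))-L(w)=1$ about the midpoint $w^*=(w+G_0(w))/2$. The second-order terms cancel, so
\[
L'(w^*)=1+O\big(E(ib)+b^{-2}\big).
\]
Integrate along the curve of midpoints and use \eqref{eq:E}. This shows that $L-\id$ varies by $O(\eta+1/b_0)$ on the part of $S_0$ above height $b_0$.

Choose $b_0$ large, and then $\eta$ so small that $L$ is close to the identity below height $b_0$. Then $|L-\id|\le\frac1{20}$ on $S_0$, and \eqref{eq:orbit} gives (4).
\end{proof}

\subsection{The renormalized family}

\begin{theorem}[Uniform bounds]\label{thm:bounds}
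There is an integer $C=C(N)\geq1$ such that, with $A=10C+10$ and suitable $\eps$ and $h_0$, the following holds. To every admissible family $(F_t)$ with rotation number $\alpha$ one can associate:
\begin{itemize}
\item an admissible family $(F^+_t)$ with rotation number $\alpha^+$;
\item a sign $s=\pm1$ and an integer $l$ with $\alpha^++l=-1/a$, where $a=s\alpha$;
\item an injective conformal or anticonformal map $\chi$ from $\Sigma=\{w\in\UHP:|\re w|\le A/\alpha\}$ into the flower.
\end{itemize}
With $T=F^+_0+l$, these satisfy the following for $w,w'\in\Sigma$.
\begin{enumerate}[label=\textnormal{(R\arabic*)}]
\item $\chi(w+s)=F(\chi(w))$ and $\chi(T(w))=\chi(w)-1$, whenever the arguments lie in $\Sigma$.
\item $|\chi(w)-\chi(w')|\le\frac23|w-w'|$.
\item $|\re\chi(w)-a\re w|\le C$.
\item If $\im w'\ge\im w$, then $\im\chi(w')\ge\im\chi(w)-C-|\re(w'-w)|$.
\item $\im\chi(w)\le\alpha\im w+m+C$. There is $x^*$ with $|x^*|\le1/\alpha$ such that $\im\chi(w)\ge\alpha\im w+m-C$ whenever $\re w=x^*$ or $\im w\ge1/\alpha$.
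\item $\chi(\Sigma)$ contains every $z\in\sigma(\{\im w>10\})$ with $|\re z|\le A-C-1$. This includes every $z$ with $\im z\ge m+C$ and $|\re z|\le A-C-1$.
\end{enumerate}
\end{theorem}

\begin{proof}
The map $G_t$ commutes with translation by $1/\alpha$. So the rule
\[
P_t(L_t(w))=L_t(w-1/\alpha)
\]
defines a holomorphic map $P_t$ on $\{\im u>8.5\}$ that commutes with $u\mapsto u+1$.

By Lemma~\ref{lem:L}(3), $P_t(u)-u\to-1/(\alpha+t)$ at $i\infty$. Use the new parameter
\[
t^+=\frac1\alpha-\frac1{\alpha+t},\qquad\text{that is,}\qquad t=\frac{\alpha^2t^+}{1-\alpha t^+}.
\]
If $|t^+|<\eps$, then $|t|\le2\eps\alpha^2$.

By Lemma~\ref{lem:L}(1), the periodic function $P_t(u)-u+1/\alpha-t^+$ has modulus less than $1$ on $\im u=9$. It vanishes at $i\infty$. By the Schwarz lemma, its modulus is at most $e^{-2\pi(\im u-9)}$ for $\im u\ge 9$. Hence the family
\[
w\mapsto P_t(w+9i)-9i+k
\]
satisfies (A1) in the parameter $t^+$, where the integer $k$ is chosen with $|k-1/\alpha|<\frac12$.

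The strip $S_t$ embeds in $\C/\Z$ under $\sigma$. Modulo $\Z$, the map $P_t$ is conjugate to the first return map of $F_t$ to $\sigma(S_t)$. So distinct attracting cycles of $P_t$ come from distinct attracting cycles of $F_t$, and (A2) holds.

If $k-1/\alpha>0$, let $F^+$ be this family, and put
\[
s=1,\qquad l=-k,\qquad \chi(w)=\sigma(L_0^{-1}(w+9i)).
\]
Otherwise, reflect the family, precompose $\chi$ with $w\mapsto-\bar w$, and put $s=-1$ and $l=k$. In both cases (R1) holds by construction.

By Lemma~\ref{lem:L}(4) and Cauchy's estimate, $|L_0'-1|\le\frac1{10}$ on the relevant set. Since $|\sigma'|\le\frac35$, we get (R2).

Finally, $L_0$ moves points by at most $\frac1{10}$. So (R3)--(R6) follow from Proposition~\ref{prop:flower}(1), (4), (5), together with \eqref{eq:K2} and \eqref{eq:K3}. The resulting constant $C$ does not depend on $A$, so the order of choices is legitimate.
\end{proof}

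\section{Towers and the angle function}\label{sec:tower}

We first show that small hedgehogs survive renormalization. We then construct $\Theta$ and prove that a dense set of its fibers is empty.

\subsection{Renormalization of hedgehogs}
Put $h_*=3h_0+20$. A non-empty closed set $K\subset\{\im z\ge h_*\}$ is called \emph{irreducible} for $F$ if:
\begin{itemize}
\item $K+1=K=F(K)$;
\item no non-empty, relatively open and closed subset $Z\subset K$ with $Z+1=Z=F(Z)$ has bounded height.
\end{itemize}

\begin{proposition}\label{prop:transfer}
Let $K$ be irreducible for $F$. Then $K\subset\sigma(\{\im w>10\})$. Moreover, there is a set $K^+$, irreducible for $F^+_0$, with $K^+\cap\Sigma=\chi^{-1}(K)$.
\end{proposition}

\begin{proof}
Let $b=h_*+10$. Suppose that $\sigma(w)\in K$ with $|\im w-b|\le1$. By \eqref{eq:orbit}, some iterate $w'$ of $w$ under $G_0$ lies within distance $b+3$ of $x_0+\Z/\alpha$, where $x_0$ is from \eqref{eq:touch}. Then $\sigma(w')\in K$, and its height is at most
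\[
h_0+\tfrac35(b+3)<h_*.
\]
This is a contradiction.

It follows that $K\setminus\sigma(\{\im w>b\})$ is open and closed in $K$, and is invariant under $F$ and under integer translations. It has bounded height by \eqref{eq:K3}. So it is empty.

By (R1), the set $\chi^{-1}(K)$ extends to a closed periodic set $K^+$ with $T(K^+)=K^+$. Its points have height at least $b-9-\frac1{10}>h_*$.

Suppose that $Z^+\subset K^+$ violates irreducibility. For $z\in K$, consider the condition $\chi^{-1}(z-k)\in Z^+$. By (R1) and (R6), it is the same for all integers $k$ with $|\re z-k|\le A-C-1$. It defines a non-empty, open and closed, invariant subset of $K$. This subset has bounded height by (R5), a contradiction.
\end{proof}

Let $f$ be as in Theorem~\ref{thm:B}. Lift the maps $e^{2\pi it}f$ by $z\mapsto c_0\rho\,e^{2\pi iz}$, and reflect if necessary. By Koebe's theorem, the lifts form an admissible family when $c_0$ is a small absolute constant.

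Put $c=c_0e^{-2\pi h_*}$. Let $H\subset\D(0,c\rho)$ be a hedgehog, and let $K_0$ be the full lift of $H\setminus\{0\}$. Since $H$ is connected, $K_0$ is irreducible.

Iterating Theorem~\ref{thm:bounds} and Proposition~\ref{prop:transfer}, we obtain a \emph{tower}. From now on the subscript denotes the level, and the parameter is $t=0$. The tower consists of:
\begin{itemize}
\item maps $F_n$, with rotation numbers $\alpha_n$ and irreducible sets $K_n$;
\item changes of variables $\chi_n$, from level $n+1$ to level $n$;
\item the associated data $s_n$, $a_n$, $m_n>0$, $x_n^*$ and $T_{n+1}$.
\end{itemize}
Put $\beta_0=1$ and $\beta_n=\alpha_0\cdots\alpha_{n-1}\le2^{-n}$.

\subsection{The angle function}

\begin{proposition}\label{prop:theta}
There are continuous functions $\Theta_n:K_n\to\R$ with $|\Theta_n(z)-\re z|\le2C$ and
\[
\Theta_n(z+1)=\Theta_n(z)+1,\qquad\Theta_n\circ F_n=\Theta_n+\alpha_n.
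\]
Moreover, for every integer $k$ with $|\re z-k|\le A-C-1$,
\begin{equation}\label{eq:theta}
\Theta_n(z)=k+a_n\,\Theta_{n+1}\big(\chi_n^{-1}(z-k)\big).
\end{equation}
\end{proposition}

\begin{proof}
First impose \eqref{eq:theta} only for $k=\lfloor\re z\rfloor$. By (R3) and $|a_n|<\frac12$, this is a contracting system of equations for the bounded functions $\Theta_n-\re$. It has a solution bounded by $2C$. This solution commutes with integer translations.

Let $d_n=\sup|\Theta_n\circ F_n-\Theta_n-\alpha_n|$. These numbers are uniformly bounded. By (R1), replacing $k$ by $k+1$ changes the right side of \eqref{eq:theta} by
\[
1+a_n\big(\Theta_{n+1}(T_{n+1}w)-\Theta_{n+1}(w)\big),\qquad w=\chi_n^{-1}(z-k).
\]
This has modulus at most $\alpha_nd_{n+1}$.

Replacing $z$ by $F_n(z)$ while keeping $k$ fixed adds exactly $a_ns_n=\alpha_n$. Since $\lfloor\re F_n(z)\rfloor$ differs from $\lfloor\re z\rfloor$ by at most one, we get $d_n\le\frac12d_{n+1}$. So $d_n=0$ for all $n$, and \eqref{eq:theta} holds for all the stated $k$.

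We can thus keep $k$ fixed near a given point. Hence the supremum over $K_n$ of the pointwise oscillation of $\Theta_n$ is at most half of that of $\Theta_{n+1}$. These suprema are bounded, so they vanish, and $\Theta_n$ is continuous.
\end{proof}

An \emph{address} of $\varphi\in\R$ is a sequence of integers $(k_n)$ such that the numbers
\[
\varphi_0=\varphi,\qquad\varphi_{n+1}=(\varphi_n-k_n)/a_n
\]
satisfy $|\varphi_n-k_n|\le3$ for all $n$. Any finite sequence obeying these inequalities extends to an address.

Given an address, the map $\chi_n+k_n$ sends the fiber $\Theta_{n+1}^{-1}(\varphi_{n+1})$ bijectively onto $\Theta_n^{-1}(\varphi_n)$. So each $z\in\Theta_0^{-1}(\varphi)$ determines points $z_n\in K_n$ with
\[
z_0=z,\qquad z_n=\chi_n(z_{n+1})+k_n,\qquad|\re z_n-\varphi_n|\le2C.
\]

\subsection{Empty fibers}

\begin{lemma}\label{lem:diverge}
We have $\sum_n\beta_nm_n=\infty$.
\end{lemma}

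\begin{proof}
Suppose not. Put
\[
y_n=\sum_{j\ge n}\frac{\beta_j}{\beta_n}(m_j+C+1),\qquad\text{so that}\qquad y_n=m_n+C+1+\alpha_ny_{n+1}.
\]
For $z\in\UHP$, let $\ell_n(z)\le\infty$ be the supremum of those $\ell$ for which $z,F_n(z),\dots,F_n^\ell(z)$ all lie in $\UHP$.

Let $\im z\ge y_n$, and translate $z$ by an integer so that $-C-2\le\re z\le-C-1$. By (R6) we can write $z=\chi_n(w)$. By (R5) we have $\im w\ge y_{n+1}$, and by (R3) we have $s_n\re w<0$.

We claim that $\ell_n(z)\ge\ell_{n+1}(w)+1$. Add $s_n$ to $w$ repeatedly until $s_n\re w\in[1/\alpha_n,1/\alpha_n+1)$. By (R1), this amounts to at least one iterate of $F_n$.

If $T_{n+1}$ maps the resulting point into $\UHP$, apply it. By (R1), this only translates the image under $\chi_n$ by $-1$. By (A1), it brings $s_n\re w$ into $[-1,2)$, and $2<1/\alpha_n$. So we can repeat the procedure. Each round uses one iterate of $F_{n+1}$ and produces at least one iterate of $F_n$. This proves the claim.

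By induction, $\ell_0(z)=\infty$ whenever $\im z\ge y_0$. So the iterates of $f$ are uniformly bounded near $0$. This implies that $f$ is linearizable \cite[\S11]{Mil06}, a contradiction.
\end{proof}

\begin{proposition}\label{prop:empty}
The set of $\varphi\in\R$ with $\Theta_0^{-1}(\varphi)=\emptyset$ is dense.
\end{proposition}

\begin{proof}
This set is invariant under translation by $1$ and by $\alpha_0$, so it suffices to find one element.

Let $k_0=0$, and let $k_{n+1}$ be an integer nearest to $x_n^*$. Then $|a_nk_{n+1}|\le\frac54$. Hence $(k_n)$ is an address of
\[
\varphi=a_0k_1+a_0a_1k_2+\cdots.
\]
If $z$ lies in the fiber of $\varphi$, then $|\re z_{n+1}-x_n^*|\le2C+4$. By (R2) and (R5),
\[
\im z_n\ge\alpha_n\im z_{n+1}+m_n-O(1).
\]
Iterating gives $\im z\ge\sum_{j<n}\beta_jm_j-O(1)$ for every $n$. This contradicts Lemma~\ref{lem:diverge}.
\end{proof}

\section{The topology of hedgehogs}\label{sec:topology}

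In this section we prove Theorem~\ref{thm:B}. The function $\Theta_0$ descends to a continuous map $\Theta:H\setminus\{0\}\to\R/\Z$. We change its sign if the initial family was reflected. Then $\Theta\circ f=\Theta+\theta$.

For $\varphi\in\R$, let $I_\varphi\subset H$ be the projection of $\Theta_0^{-1}(\varphi)$, together with $0$. We identify $I_\varphi\setminus\{0\}$ with this fiber.

\subsection{Fibers are arcs}\label{ss:arcs}
By Proposition~\ref{prop:empty}, $\Theta$ is constant on every connected subset of $H\setminus\{0\}$.

We use the boundary bumping theorem \cite[Chapter V]{Nad92} in the following form. If $Y$ is a non-degenerate continuum and $p\in Y$, then every component of $Y\setminus\{p\}$ has $p$ in its closure. It follows that each $I_\varphi$ is a continuum.

Fix an address of $\varphi$, and put $M=8C+2$. For $z,z'$ in the fiber, write $z\prec z'$ if
\begin{equation}\label{eq:order}
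\im z'_n-\im z_n>M
\end{equation}
for some $n$. Put $z\prec0$ for all $z$ in the fiber.

\begin{lemma}\label{lem:order}
If $I_\varphi\neq\{0\}$, then it is an arc with one end at $0$, and $\prec$ is the order along this arc towards $0$. In particular, $\prec$ does not depend on the address.
\end{lemma}

\begin{proof}
Recall that $|\re(z_n-z_n')|\le4C$ for all $n$. Suppose that \eqref{eq:order} holds at level $n$. Since $M>5C$, property (R4) gives $\im z'_{n+1}>\im z_{n+1}$. Then (R2) gives
\[
\im z'_{n+1}-\im z_{n+1}\ge\tfrac32M-4C>M.
\]
So \eqref{eq:order} persists at all deeper levels. Hence $\prec$ is antisymmetric and transitive.

If $z\ne z'$, then $|z_n-z'_n|\to\infty$ by (R2), while the horizontal distance stays bounded. So $\prec$ is a linear order.

Condition \eqref{eq:order} is open. It also holds at level $0$ when $z'$ is close to $0\in H$. Thus the open rays of $\prec$ are open in $I_\varphi$. By compactness, the topology of $I_\varphi$ is the order topology. A non-degenerate metric continuum with an order topology is an arc.
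\end{proof}

Every subcontinuum of $H$ that omits $0$ is contained in one $I_\varphi$. By boundary bumping, every subcontinuum containing $0$ meets each $I_\varphi$ in a connected set containing $0$. So any two subcontinua have connected intersection.

There are infinitely many non-degenerate $I_\varphi$, since $\theta$ is irrational. Hence $H$ is a fan with top $0$, and these arcs are its hairs. Together with Proposition~\ref{prop:empty}, this proves statement (2).

\subsection{Smoothness}
Let $z^j\to z$ in $H$, and let $u^j\in[0,z^j]$ converge to $u$. We claim that $u\in[0,z]$.

We may assume that $u\ne0$, and we work with lifts lying in common fibers. Since $u^j\prec z^j$ fails, we have $\im u^j\ge\im z^j-M$. So $z\neq0$. By continuity, $u$ and $z$ lie in the same fiber, over some $\varphi$.

Suppose that $u\prec z$. Take an address of $\varphi$ with $|\varphi_i-k_i|\le\frac12$ for all $i$, and a level $n$ with $\im z_n-\im u_n>M$. For large $j$, the integers $k_0,\dots,k_{n-1}$ begin an address of $\Theta_0(z^j)$. By continuity $u^j\prec z^j$, a contradiction. This proves the claim.

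Every Hausdorff limit of the arcs $[0,z^j]$ is therefore a subcontinuum of $[0,z]$ containing both ends. So it equals $[0,z]$, and the fan $H$ is smooth.

\subsection{Accessible points}\label{ss:access}
Fix $\varphi$ and an address. Put
\[
\Pi_n=\{w\in\UHP:|\re w-\varphi_n|<6C+2\}.
\]
By (R3), the map $\chi_n+k_n$ sends $\Pi_{n+1}$ into $\Pi_n$. Hence
\[
\Psi_n=(\chi_0+k_0)\circ\cdots\circ(\chi_{n-1}+k_{n-1}):\Pi_n\to\Pi_0
\]
is a conformal or anticonformal embedding. It is $(2/3)^n$-Lipschitz, and it tends to $i\infty$ at $i\infty$. Also $\Psi_n^{-1}(K_0)=K_n\cap\Pi_n$.

\begin{lemma}\label{lem:endpoints}
Let $J\subset\C$ be a non-degenerate arc with $J\cap K_0=\{z\}$. Then $z$ is the endpoint of its hair.
\end{lemma}

\begin{proof}
Suppose that $z'\prec z$. At level $n$, the part of the hair beyond $z'$ becomes a curve $\Gamma_n\subset K_n$ from $z'_n$ to $i\infty$. It lies in the strip $|\re w-\varphi_n|\le2C$. The translates $\Gamma_n\pm(4C+1)$ lie in $K_n\cap\Pi_n$, on opposite sides of this strip.

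For large $n$ we have $\im z_n>\im z_n'$. Remove the two translates from $\{\im w>\im z'_n\}$, and let $D_n$ be the component containing $z_n$. Then $\overline{D_n}\subset\Pi_n$. The boundary of $D_n$ consists of points of $K_n$ and of points of height $\im z'_n$.

The images under $\Psi_n$ of the latter points lie within $O((2/3)^n)$ of $z'$, and $z'\notin J$. So for large $n$, the arc $J$ does not meet the boundary of $\Psi_n(D_n)$. It contains $z$, and therefore $J\subset\Psi_n(D_n)$.

Every point of $D_n$ is within $O(1)$ of $\Gamma_n$. So every point of $J$ is within $O((2/3)^n)$ of $K_0$. Letting $n\to\infty$ gives $J\subset K_0$, a contradiction.
\end{proof}

A disk in $H\setminus\{0\}$ would lie in a single hair, so $H$ has empty interior. Given a point outside $K_0$, the segment to a nearest point of $K_0$ satisfies the hypothesis of Lemma~\ref{lem:endpoints}. Hence the endpoints are dense in $H$. By the uniqueness theorem quoted in \S\ref{ss:defs}, $H$ is a Lelek fan. This proves statement (1).

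To finish statement (3), take $\varphi$ with an empty fiber. The two sets
\[
\{z\in K_0:\pm(\Theta_0(z)-\varphi)>0\}\ \cup\ \{z\in\C:\pm(\re z-\varphi)\ge2C+1\}
\]
are closed and disjoint. Separate them by a regular level set of a smooth function.

By unicoherence of the plane, one component of this level set separates the two half-planes. It is a properly embedded curve in a vertical strip, and one of its ends tends to $i\infty$. It avoids $K_0$, so it projects to a path in $\C\setminus H$ that lands at $0$.

\subsection{Zero area}
Let $z\in K_0$, and fix an address of $\Theta_0(z)$. Suppose that $\im z_{n+1}\ge1/\alpha_n$ for all large $n$. Then (R5) gives
\[
\im z_n\ge\alpha_n\im z_{n+1}+m_n-C
\]
for all large $n$, which contradicts Lemma~\ref{lem:diverge}.

So $\im z_{n+1}<1/\alpha_n$ for infinitely many $n$. For these $n$, property (R5) gives $\im z_n\le m_n+C+1$.

The set $K_n$ lies in the flower of $F_n$, which is periodic. Apply Proposition~\ref{prop:flower}(6) at the height $\min\{\im z_n,m_n\}$. It gives a disk $B_n$ of radius $\asymp1$, disjoint from $K_n$, at distance $O(1)$ from $z_n$. After an integer translation, $B_n\cup\{z_n\}$ has bounded hyperbolic diameter in $\Pi_n$.

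By Koebe's theorem, $\Psi_n(B_n)$ contains a disk of some radius $r_n\lesssim(2/3)^n$ at distance $O(r_n)$ from $z$. This disk avoids $K_0$. So no point of $K_0$ is a Lebesgue density point, and $H$ has zero area.

This completes the proof of Theorem~\ref{thm:B}, and hence of Theorem~\ref{thm:A}.

\subsection{Proof of Corollary \ref{cor:D}}
Pass to an iterate, and let $H$ be a small hedgehog, which exists by \cite{PM97}. A Lelek fan has uncountably many hairs. So it remains to see that $H$ lies in the Julia set.

By Sullivan's theorem and the classification of Fatou components \cite[\S16]{Mil06}, the orbit of a Fatou point in $H$ would accumulate either on a cycle or on a union of Jordan curves. A fan contains no Jordan curve. By Theorem~\ref{thm:A}(2), the only cycle in $H$ is the Cremer point, and it is not the limit of a Fatou orbit. \qed

\section{Larger hedgehogs}

The smallness of $H$ is used once: it places $H$ deep inside a domain on which the whole family $e^{2\pi it}f$ satisfies (A1). Now let $H$ be an arbitrary hedgehog with a neighborhood on which $f$ is injective. Suppose that some renormalization of the family is admissible on a domain that contains the renormalized hedgehog with the margin $h_*$. Then the tower of Section~\ref{sec:tower} can be started from that level.

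What is missing is a uniform estimate for the dependence of deep renormalizations on $t$ near such a hedgehog. We do not prove one here. Mother Hedgehogs would in addition require control at the critical points, of the kind provided by \cite{DL22,DLZ26}.

\end{document}
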